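\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Med}{median}

\title{A note on the smoothed growth factor of Gaussian elimination\\ with partial pivoting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
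We show that the smoothed growth factor of Gaussian elimination with partial pivoting, under Gaussian noise of inverse polynomial size, is $n^{\Theta(\log\log n)}$. This disproves the conjecture of Spielman and Teng that it is polynomial. For the lower bound, we construct an orthogonal matrix such that \emph{every} real matrix within inverse polynomial distance of it has superpolynomial growth.

The upper bound improves the estimate $n^{O(\log n)}$ of Sankar, and applies to complex random matrices with independent, uniformly anti-concentrated entries. For centered sub-Gaussian entries, such as random signs, the same argument gives polynomial growth, extending a theorem of Huang and Tikhomirov on Gaussian matrices.

The probabilistic input is a multidimensional form of an anti-concentration inequality of Jain and Silwal. Both bounds come from a recursion over $\log\log n$ scales, each roughly the square root of the previous one.
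\end{abstract}

\section{Introduction}

\subsection{The growth factor of inhomogeneous random matrices}
\emph{Gaussian elimination with partial pivoting} transforms an $n\times n$ complex matrix $A=A^{(0)}$ as follows. At step $k\in[n]$, it selects a row $p$ for which $|A^{(k-1)}_{p,k}|$ is largest, and sets
\[
A^{(k)}_{i,j}:=A^{(k-1)}_{i,j}-\frac{A^{(k-1)}_{i,k}}{A^{(k-1)}_{p,k}}\,A^{(k-1)}_{p,j}\qquad(i,j\in[n]).
\]
In this description the pivot row becomes zero instead of being moved to the top. Ties may be broken by any rule that looks only at the first $k$ columns. If the $k$-th column of $A^{(k-1)}$ vanishes, the algorithm halts, and we set $A^{(k)}=\dots=A^{(n)}=0$. The \emph{growth factor} is
\[
g(A):=\frac{\max_{i,j,k}|A^{(k)}_{i,j}|}{\max_{i,j}|A_{i,j}|},
\]
with $g(0):=1$. Wilkinson \cite{Wil} showed that this quantity controls the backward error of the algorithm. It can be as large as $2^{n-1}$, yet it is almost always small in practice. The experiments of Trefethen and Schreiber \cite{TS} indicate slow polynomial growth for random matrices with a variety of entry distributions.

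Our first result bounds $g(A)$ under the hypothesis that Jain and Silwal \cite{JS} used to study least singular values and empirical spectral distributions. We say that a complex random variable $\xi$ is \emph{$b$-anti-concentrated}, for $b\in(0,1)$, if
\[
\Pr\left(b\leq|\widetilde{\xi}|\leq b^{-1}\right)\geq b,
\]
where $\widetilde\xi=\xi-\xi'$ and $\xi'$ is an independent copy of $\xi$. Adding a constant to $\xi$ does not affect this condition.

\begin{theorem}\label{thm:upper}
Let $A$ be an $n\times n$ complex random matrix with independent $b$-anti-concentrated entries, and let $\gamma>0$. The following hold for $n\geq n_0$.
\begin{enumerate}
\item With probability at least $1-n^{-\gamma}$,
\[
g(A)\leq n^{C}\left(2+\|A\|_{\HS}\right)^{C\log\log n}.
\]
\item If in addition $\E\exp(|A_{i,j}-\E A_{i,j}|^2/B^2)\leq2$ for all $i,j$, then with probability at least $1-n^{-\gamma}$,
\[
g(A)\leq n^{C}\left(2+\|\E A\|\right)^{C\log\log n}.
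\]
\end{enumerate}
Here $C$ depends only on $b$ and $\gamma$, and $n_0$ depends only on $b$, $\gamma$ and, in part 2, on $B$.
\end{theorem}

When $\E A=0$, part 2 gives $g(A)\leq n^{O(1)}$. Huang and Tikhomirov \cite{HT} proved such a bound for matrices with i.i.d.\ standard Gaussian entries. We are not aware of an earlier polynomial bound for discrete entries.

Matrices with an arbitrary mean are the subject of smoothed analysis. Let $\Xi$ be an $n\times n$ matrix of independent real standard Gaussians, and let $A=\bar A+\sigma\Xi$, where $\bar A$ is real, $\|\bar A\|\leq1$ and $0<\sigma\leq1/2$. For elimination \emph{without} pivoting, Sankar, Spielman, and Teng \cite{SST} showed that the growth is typically polynomial in $n/\sigma$. Pivoting is harder to analyze because the order of the rows depends on the noise. The best previous estimate that we know of is due to Sankar \cite{San}, who proved that with high probability,
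\[
g(A)\leq(n/\sigma)^{O(\log n)}.
\]
Theorem \ref{thm:upper} lowers the exponent to $O(\log\log n)$, and allows the noise to be discrete, heavy-tailed, or not identically distributed.

From \cite{JS} we take the idea that uniform anti-concentration, combined with a Fourier estimate for sums of independent complex variables, can replace any finer information on the entries. From \cite{HT} we take the strategy of reducing the number of exceptional singular values in rounds, and of beating a union bound over pivot sets with a tail estimate of the form $\exp(-cq^2)$. Our way of carrying out a round uses only the randomness of the columns that have not yet been reached, so we never need the distribution of the remaining rows conditioned on the earlier pivots.

\subsection{Superpolynomial growth that survives perturbation}
We define the \emph{smoothed growth factor} by
\[
g(n,\sigma):=\sup\left\{\Med g(\bar A+\sigma\Xi):\bar A\in\R^{n\times n},\ \|\bar A\|\leq1\right\}.
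\]
Spielman and Teng \cite{ST} conjectured that $g(\bar A+\sigma\Xi)$ is unlikely to exceed a fixed power of $n/\sigma$; see also the discussion in \cite{HT}. Their conjecture includes a rate of decay for the tail. Whatever the rate, it would imply that $g(n,\sigma)\leq(n/\sigma)^{O(1)}$. Our second result shows that even this consequence is false, and that no other choice of small real noise can restore it.

\begin{theorem}\label{thm:lower}
There are absolute constants $c,N_0>0$ with the following property. Let $n$ be a positive integer, let $\epsilon>0$, and suppose that $N:=\min(n,1/\epsilon)\geq N_0$. Then there is an $n\times n$ real orthogonal matrix $U$ such that
\[
g(U+\Delta)\geq N^{c\log\log N}
\]
for every real matrix $\Delta$ with $\max_{i,j}|\Delta_{i,j}|\leq\epsilon$, however ties are broken.
\end{theorem}

The two theorems match up to the constants in the exponents.

\begin{corollary}\label{cor:smoothed}
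For every $\alpha\geq1$ there are $c,C>0$ such that, for all large $n$ and all $n^{-\alpha}\leq\sigma\leq1/2$,
\[
n^{-1}\sigma^{-c\log\log n}\leq g(n,\sigma)\leq n^{C}\sigma^{-C\log\log n}.
\]
\end{corollary}

Thus $g(n,n^{-a})=n^{\Theta(\log\log n)}$ for every fixed $a>0$. In the range of the corollary, the smoothed growth factor is polynomial in $n$ if and only if $\log(1/\sigma)=O(\log n/\log\log n)$.

\begin{remark}
By \cite{SST}, the pivot order in Theorem \ref{thm:lower} has to depend on $\Delta$. In our construction the choice of pivots records the effect of the perturbation and then cancels it. The constant $c$ that we obtain is very small, so the theorem says nothing about matrices of practical size. All statements in this note concern exact arithmetic.
\end{remark}

\noindent{\bf Notation: }We write $[n]=\{1,\dots,n\}$ and let $e_i$ be the standard basis vectors. The Euclidean norm is $\|\cdot\|_2$, the Hilbert--Schmidt norm is $\|\cdot\|_{\HS}$, and $\log$ is the natural logarithm. Outside Section \ref{sec:lower}, which has its own conventions, $\|\cdot\|$ is the Euclidean operator norm and distances are Euclidean.

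\section{Anti-concentration for projections of inhomogeneous complex random vectors}\label{sec:anti}

We need to know that a vector with independent anti-concentrated coordinates rarely lies near a subspace of large codimension. The case $q=1$ of the next proposition is Lemma 2.8 of \cite{JS}. We begin, as is done there, with the Gaussian-weighted Fourier bound of Tao and Vu \cite{TV}, and then use concentration in the frequency variable to obtain decay in $q$. Related estimates for real vectors appear in \cite{RV}.

\begin{proposition}\label{prop:anti}
For every $b\in(0,1)$ there is $c_0=c_0(b)\in(0,1)$ with the following property. Let $X\in\C^n$ have independent $b$-anti-concentrated coordinates, and let $Q$ be a $q\times n$ matrix with orthonormal rows. Then
\[
\sup_{a\in\C^q}\Pr\left(\|QX-a\|_2\leq c_0\sqrt q\right)\leq\exp(-c_0q).
\]
\end{proposition}

\begin{proof}
Let $\xi$ be a standard Gaussian vector in $\R^{2q}=\C^q$, and let $w:=\xi^*Q$, so that $\|w\|_2=\|\xi\|_2$. Since $\exp(-\|z\|_2^2/2)=\E_\xi\exp(\mathrm{i}\Re(\xi^*z))$, independence gives
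\[
\E\exp\left(-\tfrac{b^2}{2}\|QX-a\|_2^2\right)\leq\E_\xi\prod_{j=1}^n\left|\E_X\exp\left(\mathrm{i}\Re(bw_jX_j)\right)\right|.
\]
The square of the $j$-th factor equals $1-2\E_X\sin^2(\Re(bw_j\widetilde X_j)/2)$. The right side is therefore at most $\E_\xi\exp(-f(\xi)^2)$, where
\[
f(\xi):=\bigg(\sum_{j=1}^n\E_X\left[\sin^2\left(\tfrac12\Re(bw_j\widetilde X_j)\right)\boldsymbol 1\left[b\leq|\widetilde X_j|\leq b^{-1}\right]\right]\bigg)^{1/2}.
\]
By the triangle inequality in $L^2$, the function $f$ is $\frac12$-Lipschitz. Also $f(0)=0$.

Fix a value of $\widetilde X_j$ with $b\leq|\widetilde X_j|\leq b^{-1}$. Then $\Re(bw_j\widetilde X_j)$ is a centered Gaussian with standard deviation $\tau=b|\widetilde X_j|\|Qe_j\|_2\leq1$, and the squared sine has mean $(1-e^{-\tau^2/2})/2\geq\tau^2/8$. As $\sum_j\|Qe_j\|_2^2=q$, we obtain
\[
\E f^2\geq\mu:=b^5q/8.
\]

\textbf{Case I: }$\mu\geq6$. For a $\frac12$-Lipschitz function, the Gaussian Poincar\'e and concentration inequalities (see \cite{BLM}) state that $\operatorname{Var}f\leq1/4$ and $\Pr(f\leq\E f-u)\leq e^{-2u^2}$ for $u\geq0$. Hence $\E f\geq\sqrt{3\mu}/2$ and $\Pr(f\leq\sqrt\mu/2)\leq e^{-\mu/4}$. It follows that $\E e^{-f^2}\leq2e^{-\mu/4}\leq e^{-\mu/8}$.

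\textbf{Case II: }$\mu<6$. Now $q$ is bounded in terms of $b$. From $f\leq\|\xi\|_2/2$ we get $\E f^4\leq q^2/2$, so the Paley--Zygmund inequality gives $\Pr(f^2\geq\mu/2)\geq b^{10}/128$. Thus $\E e^{-f^2}$ is bounded away from $1$ in terms of $b$.

In both cases $\E e^{-f^2}\leq e^{-c'q}$ for some $c'=c'(b)>0$. By Markov's inequality, the probability in the statement is at most $\exp(c_0^2q/2-c'q)$, and it remains to take $c_0$ small.
\end{proof}

The following consequence is an overcrowding estimate of the kind proved by Nguyen \cite{Ngu} for i.i.d.\ matrices.

\begin{lemma}\label{lem:crowd}
Let $X$ be an $n\times t$ matrix with independent $b$-anti-concentrated entries, and let $Q$ be a deterministic $t\times n$ matrix with orthonormal rows. For every integer $q\geq1$,
\[
\Pr\left(QX\text{ has at least $q$ singular values in }[0,c_0/t]\right)\leq2^t\exp(-c_0q^2).
\]
\end{lemma}

\begin{proof}
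We may assume that $q\leq t$. On the event in question, $Y:=QX$ is within $c_0/t$ in operator norm of a matrix $Y'$ of rank at most $t-q$. Among the sets of columns of $Y'$ that form a basis of its column space, choose one of largest volume. By Cramer's rule, every column of $Y'$ is a combination of these with coefficients of modulus at most $1$. So there is a set $S\subset[t]$ of size $t-q$ such that every column of $Y$ is within $(t-q+1)c_0/t\leq c_0$ of the span of the columns of $Y$ indexed by $S$.

Fix $S$ and condition on the columns of $X$ indexed by $S$. Choose a $q\times t$ matrix $Q'$ with orthonormal rows that annihilates the corresponding columns of $Y$. Then $Q'Q$ has orthonormal rows, and each of the $q$ remaining columns $x$ of $X$ must satisfy $\|Q'Qx\|_2\leq c_0$. By Proposition \ref{prop:anti} and independence, this has probability at most $\exp(-c_0q^2)$. There are at most $2^t$ choices of $S$.
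\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}

Throughout this section $n$ is large in terms of $b$ and $\gamma$, and $x_1,\dots,x_n$ are the columns of $A$. Write $A^{(k)}=M_kA$, where $M_0=I$ and the rows $m_{k,i}$ of $M_k$ evolve by
\begin{equation}\label{eq:update}
m_{k+1,i}=m_{k,i}-\frac{m_{k,i}x_{k+1}}{m_{k,p}x_{k+1}}\,m_{k,p}.
\end{equation}
Here $p$ is the pivot row of step $k+1$, so the fraction has modulus at most $1$. Once the algorithm halts we set $M_k=0$. The matrix $M_k$ depends only on $x_1,\dots,x_k$. We measure it by its volumes and its widths:
\[
D_s(k):=\max_{i_1,\dots,i_s}\|m_{k,i_1}\wedge\dots\wedge m_{k,i_s}\|_2,\qquad
w_r(k):=\min_{\dim F\leq r}\ \max_i\ \dist(m_{k,i},F),
\]
where $F$ ranges over linear subspaces and $D_0(k):=1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:gD}
g(A)\leq\sqrt n\max_kD_1(k).
\end{equation}

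Call a nonempty set $J\subset[n]$ \emph{admissible at time $k$} if the rows $(m_{k,i})_{i\in J}$ are linearly independent. In that case let $Q_{k,J}$ be the matrix obtained by applying the Gram--Schmidt process to these rows. Let $K=K(A)$ be the least number $K\geq1$ such that
\begin{equation}\label{eq:K}
\|Q_{k,J}x_j\|_2\leq K|J|\log n\quad\text{for all $0\leq k<j\leq n$ and all $J$ admissible at time $k$.}
\end{equation}
Both parts of the theorem will follow from one estimate.

\begin{proposition}\label{prop:upper}
With probability at least $1-n^{-\gamma}$, we have $\max_kD_1(k)\leq n^CK^{C\log\log n}$, where $C=C(b,\gamma)$.
\end{proposition}

We first isolate the two events on which this holds. Say that step $k+1$ is \emph{good} if $\max_i|m_{k,i}x_{k+1}|\geq c_0D_1(k)$.

\begin{lemma}\label{lem:events}
There are $\beta\in(0,1)$ and $C_1\geq1$, depending only on $b$ and $\gamma$, such that the following hold with probability at least $1-n^{-\gamma}$.
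\begin{enumerate}
\item Any $t\geq C_1\log n$ consecutive steps include at least $\beta t$ good steps.
\item For every $k$ and every $J$ admissible at time $k$ with $t:=|J|\leq n-k$, the matrix $Q_{k,J}[x_{k+1},\dots,x_{k+t}]$ has at most $C_1\sqrt{t\log n}$ singular values in $[0,c_0/t]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on $x_1,\dots,x_k$. If $M_k=0$, step $k+1$ is good. Otherwise, Proposition \ref{prop:anti}, applied with $q=1$ to a longest row of $M_k$ after normalization, shows that it is good with probability at least $2\beta:=1-e^{-c_0}$. By Azuma's inequality, a given block of $t$ steps violates the first assertion with probability at most $\exp(-\beta^2t/2)$. There are at most $n^2$ blocks.

Under the same conditioning $Q_{k,J}$ is deterministic. By Lemma \ref{lem:crowd}, the second assertion fails with probability at most $n\sum_{t\geq1}(2n)^t\exp(-c_0C_1^2t\log n)$. Both bounds are small enough when $C_1$ is large.
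\end{proof}

The rest of the proof of Proposition \ref{prop:upper} is deterministic. It compares volumes in consecutive dimensions, in the spirit of Wilkinson's analysis of complete pivoting \cite{Wil}. Following a product of singular values while a random matrix is revealed is also central to the work of Sah, Sahasrabudhe, and Sawhney \cite{SSS}.

\begin{lemma}\label{lem:volumes}
For every $s\geq0$, the following hold.
\begin{enumerate}
\item $D_s(k+1)\leq(s+1)D_s(k)$.
\item If step $k+1$ is good and $M_k\neq0$, then $D_s(k+1)\leq c_0^{-1}K(s+1)(\log n)\,D_{s+1}(k)/D_1(k)$.
\item $D_{s+1}(k)\leq(s+1)w_s(k)D_s(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For part 1, expand a wedge product of $s$ rows using \eqref{eq:update}. The terms containing $m_{k,p}$ twice vanish. At most $s+1$ terms remain, each of norm at most $D_s(k)$.

Part 2 is trivial for $s=0$. For $s\geq1$, let $\omega\neq0$ be the wedge product of the rows of $M_{k+1}$ indexed by a set $I$ of size $s$. Then $p\notin I$, and by \eqref{eq:update}, $m_{k,p}\wedge\omega$ is, up to sign, the wedge product of the rows of $M_k$ indexed by $J:=I\cup\{p\}$. The rows of $M_{k+1}$ annihilate $x_{k+1}$, so contracting $m_{k,p}\wedge\omega$ with $x_{k+1}$ gives $(m_{k,p}x_{k+1})\,\omega\neq0$. Hence $J$ is admissible at time $k$. Computing the same contraction in an orthonormal basis of the span of these rows, we find
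\[
|m_{k,p}x_{k+1}|\,\|\omega\|_2=\|m_{k,p}\wedge\omega\|_2\,\|Q_{k,J}x_{k+1}\|_2\leq D_{s+1}(k)\,K(s+1)\log n.
\]
Since the step is good, $|m_{k,p}x_{k+1}|\geq c_0D_1(k)$, and part 2 follows.

For part 3, take $s+1$ rows of $M_k$ and project them orthogonally onto a subspace attaining $w_s(k)$. The projections satisfy a linear relation whose largest coefficient has modulus $1$. So one of the rows is within $(s+1)w_s(k)$ of the span of the others.
\end{proof}

The next lemma is one round of the recursion. If at all times $M_k$ is large in at most $r$ directions, then once in every $O(r)$ steps it is not large in any direction. In the short time since this last happened, only $O(\sqrt{r\log n})$ directions can have become large.

\begin{lemma}\label{lem:round}
Suppose that the conclusions of Lemma \ref{lem:events} hold. Let $r\geq C_1\log n$ be an integer, let $R\geq1$, and assume that $w_r(k)\leq R$ for all $k$. Set $\Lambda:=Kr^3$, $t:=\lceil2r/\beta\rceil$ and $C_2:=3+5/\beta$. Then, for every $0\leq k\leq n$:
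\begin{enumerate}
\item there is $k'\geq0$ with $k-t\leq k'\leq k$ and $D_1(k')\leq\Lambda^{C_2-1}R$;
\item $w_q(k)\leq\Lambda^{C_2}R$ for every integer $q\geq C_1\sqrt{t\log n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Theta:=\Lambda^{5/\beta}$, and call a time $k$ \emph{calm} if $D_1(k)\leq\Lambda^2\Theta R=\Lambda^{C_2-1}R$. Time $0$ is calm. Consider
\[
\Psi(k):=\max_{0\leq s\leq r}\frac{D_s(k)}{(\Lambda R)^s}\geq1.
\]
At a calm time, Hadamard's inequality gives $\Psi(k)\leq(\Lambda\Theta)^r$. Part 1 of Lemma \ref{lem:volumes} gives $\Psi(k+1)\leq\Lambda\Psi(k)$ at every step. By part 3, the bound $D_s(k)\leq(\Lambda R)^s\Psi(k)$ also holds for $s=r+1$. Hence, if time $k$ is not calm and step $k+1$ is good, part 2 yields
\[
D_s(k+1)\leq\frac{\Lambda\,(\Lambda R)^{s+1}\Psi(k)}{\Lambda^2\Theta R}\qquad(0\leq s\leq r),
\]
that is, $\Psi(k+1)\leq\Psi(k)/\Theta$.

Suppose that a time $k$ is calm and none of the times $k+1,\dots,k+t+1\leq n$ is. At least $\beta t$ of the steps $k+2,\dots,k+t+1$ are good, so
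\[
1\leq\Psi(k+t+1)\leq(\Lambda\Theta)^r\Lambda^{t+1}\Theta^{-\beta t}\leq\Lambda^{2t}\Theta^{-\beta t/2}=\Lambda^{-t/2}.
\]
This contradiction proves the first assertion.

For the second, let $k'$ be given by the first. We may assume that $k'<k$ and $M_k\neq0$. Let $J$ be the set of pivot rows of steps $k'+1,\dots,k$, and let $X:=[x_{k'+1},\dots,x_k]$. These pivots are nonzero, so $J$ is admissible at time $k'$ and $Y:=Q_{k',J}X$ is invertible. The row $m_{k,i}$ annihilates $X$, and it differs from $m_{k',i}$ by an element of the row space of $Q_{k',J}$. Therefore
\[
m_{k,i}=m_{k',i}-(m_{k',i}X)\,Y^{-1}Q_{k',J}.
\]
By Lemma \ref{lem:events}, we can write $Y^{-1}=Z_0+Z_1$, where $Z_0$ has rank at most $q$ and $\|Z_1\|\leq t/c_0$. By \eqref{eq:K} for singletons, $\|m_{k',i}X\|_2\leq\sqrt t\,K(\log n)D_1(k')$. So every $m_{k,i}$ is within
\[
\left(1+c_0^{-1}t^{3/2}K\log n\right)D_1(k')\leq\Lambda D_1(k')
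\]
of the row space of $Z_0Q_{k',J}$. In the last inequality we used $t=O(r)$, $\log n\leq r$, and that $n$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
We work on the event of Lemma \ref{lem:events}. Let
\[
L:=6C_1^2\beta^{-1}\log n,\qquad r_j:=\lceil Ln^{2^{-j}}\rceil,\qquad t_j:=\lceil2r_j/\beta\rceil,\qquad h:=\lceil\log_2\log n\rceil.
\]
Since $t_j\leq6\beta^{-1}Ln^{2^{-j}}$, we have $C_1\sqrt{t_j\log n}\leq r_{j+1}$. Since $r_0\geq n$, we have $w_{r_0}(k)=0$ for all $k$. Set $R_0:=1$ and $R_{j+1}:=(Kr_j^3)^{C_2}R_j$. Part 2 of Lemma \ref{lem:round} shows by induction that $w_{r_j}(k)\leq R_j$ for all $j$ and $k$.

Now apply part 1 of that lemma with $r=r_h$. As $D_1$ at most doubles in each step,
\[
\max_kD_1(k)\leq2^{t_h}R_{h+1}=2^{t_h}K^{C_2(h+1)}\prod_{j=0}^hr_j^{3C_2}.
\]
Finally, $t_h=O(\log n)$ and $\prod_{j\leq h}r_j\leq(2L)^{h+1}n^2\leq n^3$.
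\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
We use \eqref{eq:gD} and Proposition \ref{prop:upper} with $\gamma+1$ in place of $\gamma$, so it only remains to bound $K$. We always have $K\leq1+\|A\|_{\HS}$, which proves part 1.

In part 2, Hoeffding's inequality gives $\Pr(|v(x_j-\E x_j)|>u)\leq4\exp(-cu^2/B^2)$ for every deterministic unit row vector $v$, where $c>0$ is an absolute constant. For $k<j$ the matrix $Q_{k,J}$ is independent of $x_j$. Applying the inequality to each of its $s=|J|$ rows, we see that $\|Q_{k,J}(x_j-\E x_j)\|_2>s\log n$ with probability at most $4s\exp(-cs(\log n)^2/B^2)$. For each $s$ there are at most $n^{s+2}$ triples $(k,j,J)$. So, for large $n$, we have $K\leq1+\|\E A\|$ with probability at least $1-n^{-\gamma-1}$.
\end{proof}

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

In this section vector spaces are real. We write $x(i)=e_i^*(x)$ for the coordinates of a vector. The symbol $\|\cdot\|$ denotes the $\ell^\infty$ norm on vectors and the induced norms on functionals and operators, and distances are measured in these norms. We fix a sufficiently large integer $r$ and put
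\[
G:=(3/2)^r,\qquad\eta:=G^{-120}.
\]
All implied constants are absolute.

It is convenient to view the rows of a matrix as linear functionals and its columns as a flag, that is, a chain of subspaces $\{0\}=V_0\subset V_1\subset\dots\subset V_d=\R^d$ with $\dim V_j=j$.

\begin{definition}[System]
A \emph{system} of dimension $d$ is a pair $(\Phi,V)$, where $V$ is a flag in $\R^d$ and $\Phi$ is a finite set of functionals of norm at most $3/2$ that contains $e_1^*,\dots,e_d^*$. A finite family $\Phi'$ of functionals is a \emph{perturbation} of $\Phi$ if every member of $\Phi$ is within $\eta$ of a member of $\Phi'$, and every member of $\Phi'$ either is within $\eta$ of a member of $\Phi$ or has norm at most $1/2$.
\end{definition}

\begin{definition}[Gain]
Let $\Phi'$ be a perturbation of $\Phi$ and let $V'$ be a flag. A \emph{run} of $(\Phi',V')$ chooses, for $j=1,\dots,d$ in turn, a nonzero vector
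\[
y_j\in V'_j\cap\ker f_1\cap\dots\cap\ker f_{j-1}
\]
and a \emph{pivot} $f_j\in\Phi'$ that maximizes $|f(y_j)|$ over $f\in\Phi'$. The \emph{gain} of the run is $\|y_d\|/\dist(y_d,V'_{d-1})$. The system $(\Phi,V)$ has \emph{gain $H$ at tolerance $\rho\in(0,1)$} if, for every perturbation $\Phi'$ and every operator $E$ with $\|E\|\leq\rho$, every run of $(\Phi',(I+E)V)$ has gain at least $H$.
\end{definition}

Since $\Phi$ contains the coordinate functionals, $|f_j(y_j)|\geq(1-\eta)\|y_j\|>0$. By induction, $y_1,\dots,y_j$ is a basis of $V'_j$, and $y_j$ is determined up to a scalar by $f_1,\dots,f_{j-1}$.

The main step multiplies the gain by $G/4$, while the tolerance shrinks only by a power of the dimension. We will use it in dimensions much smaller than $G$.

\begin{proposition}\label{prop:amplify}
Let $t\geq1$, suppose that $d:=(r+1)t^2+t\leq G$, and let $G^{-41}\leq\rho\leq G^{-40}$. If a system $(\Phi^0,V^0)$ of dimension $t$ has gain $H$ at tolerance $d^2\rho$, then there is a system $(\Phi,V)$ of dimension $d$, with $|\Phi|\leq|\Phi^0|+G^{52}$, that has gain $GH/4$ at tolerance $\rho$.
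\end{proposition}

We first deduce the theorem from this.

\begin{proof}[Proposition \ref{prop:amplify} implies Theorem \ref{thm:lower}]
Let $r$ be the largest integer with $G^{150}\leq N$, and let $q:=\lfloor\frac12\log_2r\rfloor$. Define
\[
d_0:=1,\quad d_j:=(r+1)d_{j-1}^2+d_{j-1},\qquad\rho_0:=G^{-40},\quad\rho_j:=\rho_{j-1}/d_j^2.
\]
By induction $d_j\leq(r+2)^{2^j-1}$, so $\prod_{j\leq q}d_j^2\leq(r+2)^{4\sqrt r}\leq G$. Hence $d_j\leq G$ and $\rho_j\geq G^{-41}$ for $j\leq q$. The one-dimensional system with $\Phi=\{e_1^*\}$ has gain $1$ at tolerance $\rho_0$. After $q$ applications of Proposition \ref{prop:amplify}, we obtain a system $(\Phi,V)$ of dimension $d\leq G$, with $|\Phi|\leq G^{54}\leq n$, that has gain $(G/4)^q$ at tolerance $\rho_q$.

Let $P$ be the $n\times d$ matrix whose rows are the members of $\Phi$, followed by zero rows. It is injective, and $\|Px\|_2\leq\frac32G^{27}\|x\|$. By the Gram--Schmidt process, there is an invertible $d\times d$ matrix $X$ whose first $j$ columns span $V_j$ for each $j$, and such that $PX$ has orthonormal columns. Complete $PX$ to an orthogonal matrix $U$.

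Let $\Delta'$ consist of the first $d$ columns of $\Delta$. The first $d$ columns of $A:=U+\Delta$ are $P'X$, where $P':=P+\Delta'X^{-1}$. Since $\|X^{-1}x\|_2=\|Px\|_2$ and $\epsilon\leq G^{-150}$, each row of $\Delta'X^{-1}$ is a functional of norm at most $\frac32\epsilon\sqrt d\,G^{27}\leq\eta$. So the rows of $P'$ form a perturbation $\Phi'$ of $\Phi$.

By the Schur complement formula, the $j$-th column of $A^{(j-1)}$ is obtained from the $j$-th column of $A$ by adding the combination of earlier columns that makes it vanish in the earlier pivot rows. For $j\leq d$ it thus equals $P'y_j$, where $y_j\in Xe_j+V_{j-1}$ is annihilated by the earlier pivot rows of $P'$. The first $d$ steps of the elimination are therefore a run of $(\Phi',V)$.

For $v\in V_{d-1}$ we have $\|P(y_d-v)\|_2\geq1$, because $PX$ has orthonormal columns. Hence $\dist(y_d,V_{d-1})\geq\frac23G^{-27}$, and the $d$-th pivot entry has modulus at least
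\[
(1-\eta)\|y_d\|\geq\tfrac12G^{-27}(G/4)^q.
\]
The entries of $A$ have modulus at most $2$. Since $G\geq\frac23N^{1/150}$ and $q$ is of order $\log\log N$, the theorem follows.
\end{proof}

\noindent\textbf{The construction. }We turn to Proposition \ref{prop:amplify}. Let $k:=(r+1)t^2$. The first $k$ coordinates of $\R^d$ are divided into $t^2$ consecutive blocks, one for each pair $\pi=(a,b)\in[t]^2$. The coordinates in block $\pi$ are labelled $(\pi,1),\dots,(\pi,r+1)$, in this order. We identify the span of the last $t$ coordinates with $\R^t$, and write $z_a:=e_{k+a}$ for its basis vectors. For $\pi=(a,b)$, define
\[
\ell_{\pi,i}:=e_{\pi,i}-\frac12\sum_{i<i'\leq r}e_{\pi,i'}-\frac12z_b\quad(i\in[r]),\qquad
\ell_{\pi,r+1}:=e_{\pi,r+1}-\frac12z_a.
\]
The first $r$ of these follow the pattern of Wilkinson's example of exponential growth \cite{Wil}, with multipliers $-1/2$. The flag is
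\[
V_j:=\Span(\ell_1,\dots,\ell_j)\quad(j\leq k),\qquad V_{k+j}:=V_k+V^0_j\quad(j\leq t).
\]

We record three computations. First, let $\lambda_1:=3/G$ and $\lambda_i:=\frac12\sum_{i'<i}\lambda_{i'}$ for $2\leq i\leq r$. These numbers are positive and sum to $2$, and
\begin{equation}\label{eq:chain}
\sum_{i=1}^r\lambda_i\ell_{\pi,i}=\frac3G\,e_{\pi,1}-z_b\qquad\text{for }\pi=(a,b).
\end{equation}
Second, for $a\in[t]$, the functional
\[
u_a:=e_{k+a}^*+\frac12\sum_{a'\in[t]}\sum_{i=1}^r(3/2)^{r-i}e^*_{(a',a),i}+\frac12\sum_{b\in[t]}e^*_{(a,b),r+1}
\]
vanishes on $V_k$. It satisfies $u_a(z_b)=\delta_{ab}$ and $\|u_a\|+1\leq tG+2\leq dG\leq G^2$. Third,
\begin{equation}\label{eq:triangular}
\|v\|\leq G^2\max_{i\leq j}|v(i)|\qquad\text{for }v\in V_j,\ 1\leq j\leq k.
\end{equation}
To see this, write $v=\sum_{i\leq j}\alpha_i\ell_i$. For indices up to $j$, we have $\alpha_{\pi,i}=v(\pi,i)+\frac12\sum_{i'<i}\alpha_{\pi,i'}$ when $i\leq r$, and $\alpha_{\pi,r+1}=v(\pi,r+1)$. So each block contributes at most $2G\max_{i\leq j}|v(i)|$ to $\sum_i|\alpha_i|$, and $2t^2\leq G$.

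Next, for $\pi=(a,b)$, define
\[
\psi_{\pi,i}:=G^{-2}\left(u_a+e^*_{\pi,r+1}\right)\quad(i\in[r]),\qquad
\psi_{\pi,r+1}:=G^{-1}u_b-2G^5\sum_{i=1}^r\lambda_ie^*_{\pi,i}.
\]
Thus $\|\psi_{\pi,i}\|\leq1$ for $i\leq r$, and $\|\psi_{\pi,r+1}\|\leq5G^5$. Let $\Phi$ consist of the members of $\Phi^0$, acting on the last $t$ coordinates, together with the functionals
\[
\varphi_{j,s}:=\left(1-s^2/2\right)e_j^*+s\psi_j,\qquad j\in[k],\quad s\in S:=G^{-60}\Z\cap[-G^{-10},G^{-10}].
\]
We have $\varphi_{j,0}=e_j^*$, $\|\varphi_{j,s}-e_j^*\|\leq6G^{-5}$ and $k|S|\leq G^{52}$. So $(\Phi,V)$ is a system of the required size.

These choices have the following purpose. By \eqref{eq:chain}, $\R^t$ is very close to $V_k$, and this produces the gain. But if the first $k$ pivots were simply $e_1^*,\dots,e_k^*$, an error $E$ in the flag would be passed to the smaller system as the matrix $(u_a(Ez_b))_{a,b}$, whose entries can be of order $G\rho$. The family $\varphi_{j,s}$ makes the pivot search select $s\approx\psi_j(y_j)$. In this way the first $r$ pivots of block $(a,b)$ record the numbers $u_a(E\ell_{\pi,i})$. The last pivot of the block combines them according to \eqref{eq:chain} and cancels $u_a(Ez_b)$.

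For the rest of the argument, fix a perturbation $\Phi'$ of $\Phi$, an operator $E$ with $\|E\|\leq\rho$, and a run of $(\Phi',V')$, where $V':=(I+E)V$. Say that step $i\leq k$ is \emph{regular} if
\[
\|f_i-\varphi_{i,s_i}\|\leq\eta\quad\text{for some $s_i\in S$ with }|s_i|\leq G^4\rho.
\]

\begin{lemma}\label{lem:first-order}
Let $j\leq k+1$, and suppose that all steps $i<j$ are regular. Let $x\in\R^d$ satisfy $\|x\|\leq1$ and $x(i)=0$ for $i<j$. Then there is a unique $x'\in(I+E)(x+V_{j-1})$ annihilated by $f_1,\dots,f_{j-1}$. Moreover:
\begin{enumerate}
\item $\|x'-x\|\leq G^{-27}$;
\item $\psi(x')=\psi(x)+\psi(Ex)+O(G^{-27}\rho\|\psi\|)$ for every functional $\psi$ that vanishes on $V_{j-1}$;
\item $x'(i)=-s_i\psi_i(x)+O(G^{-18}\rho)$ for every $i<j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i<j$, put $\chi_i:=f_i\circ(I+E)$. Regularity gives $\|\chi_i-e_i^*\|=O(G^9\rho)$, which is at most $G^{10}\rho$. Since $G^{12}\rho\leq1/2$, it follows from \eqref{eq:triangular} that $\|v\|\leq2G^2\max_{i<j}|\chi_i(v)|$ for $v\in V_{j-1}$. So the equations $\chi_i(v)=-\chi_i(x)$, $i<j$, have a unique solution $v\in V_{j-1}$. As $|\chi_i(x)|\leq G^{10}\rho$, it satisfies $\|v\|\leq2G^{12}\rho\leq2G^{-28}$. Set
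\[
x':=(I+E)(x+v)=x+v+Ex+Ev.
\]
Parts 1 and 2 can be read off from this formula. For part 3, we expand $f_i(x')=0$:
\[
0=x'(i)+s_i\psi_i(x)+O\left(|s_i|\,\|\psi_i\|\,\|x'-x\|+s_i^2+\eta\right).
\]
The three error terms are at most $5G^{-18}\rho$, $G^{-32}\rho$ and $G^{-79}\rho$, respectively.
\end{proof}

\begin{lemma}\label{lem:pivots}
The first $k$ steps are regular, and for $\pi=(a,b)$ we may take
\begin{align}
s_{\pi,i}&=G^{-2}u_a(E\ell_{\pi,i})+O(G^{-2}\rho)\qquad(i\in[r]),\label{eq:record}\\
s_{\pi,r+1}&=-2G\,u_a(Ez_b)+O(dG\rho).\label{eq:cancel}
\end{align}
In particular, $s_{\pi,i}=O(\rho)$ for $i\in[r]$.
\end{lemma}

\begin{proof}
Suppose that the assertions hold before step $j\leq k$. After rescaling, $y_j$ is the vector $y:=\ell_j'$ provided by Lemma \ref{lem:first-order}. We first compute $\psi_j(y)$.

\textbf{Case I: }$j=(\pi,i)$ with $i\leq r$. Here $\psi_j$ vanishes on $V_j$, so part 2 of Lemma \ref{lem:first-order} gives
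\[
\psi_j(y)=\psi_j(E\ell_j)+O(G^{-27}\rho)=G^{-2}u_a(E\ell_{\pi,i})+O(G^{-2}\rho).
\]

\textbf{Case II: }$j=(\pi,r+1)$. Part 2 gives $G^{-1}u_b(y)=O(G\rho)$. Since $\psi_{\pi,i}(\ell_j)=G^{-2}$ for $i\leq r$, part 3 gives $y(\pi,i)=-G^{-2}s_{\pi,i}+O(G^{-18}\rho)$. Using \eqref{eq:record} and then \eqref{eq:chain}, we obtain
\begin{align*}
\psi_j(y)&=2G^3\sum_{i=1}^r\lambda_is_{\pi,i}+O(G\rho)\\
&=2G\,u_a\Big(E\sum_{i=1}^r\lambda_i\ell_{\pi,i}\Big)+O(G\rho)
=-2G\,u_a(Ez_b)+O(dG\rho).
\end{align*}

In both cases $\psi_j(y)=O(G^3\rho)$. We now locate the pivot. By part 1 of Lemma \ref{lem:first-order}, $|y(j)-1|\leq G^{-27}$, and all other coordinates of $y$ have modulus at most $1/2+G^{-27}$. So a member of $\Phi'$ takes a value of modulus at most $4/5$ on $y$ if it has norm at most $1/2$, or is within $\eta$ of a member of $\Phi^0$, or is within $\eta$ of some $\varphi_{i,s}$ with $i\neq j$. The members within $\eta$ of some $\varphi_{j,s}$ take values greater than $9/10$. Hence $\|f_j-\varphi_{j,s_j}\|\leq\eta$ for some $s_j\in S$.

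With $\mu:=\psi_j(y)/y(j)$, we have
\[
\varphi_{j,s}(y)=y(j)\left(1+\frac{\mu^2}{2}-\frac{(s-\mu)^2}{2}\right).
\]
Some $s\in S$ is within $G^{-60}$ of $\mu$. Comparing $f_j$ with a member of $\Phi'$ within $\eta$ of this $\varphi_{j,s}$, and using $\|y\|=y(j)$, we get $(s_j-\mu)^2\leq G^{-120}+4\eta$. Consequently,
\[
s_j=\psi_j(y)+O\left(G^{-27}|\psi_j(y)|+G^{-60}\right)=\psi_j(y)+O(G^{-19}\rho).
\]
This proves \eqref{eq:record} or \eqref{eq:cancel}, and shows that $|s_j|\leq G^4\rho$. The implied constants do not accumulate, since Case I uses only the regularity of the earlier steps, and Case II uses only their regularity and Case I.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:amplify}]
Let $W:=\ker f_1\cap\dots\cap\ker f_k$, which is a complement of $V'_k$. Lemma \ref{lem:first-order} with $j=k+1$ defines a linear isomorphism $x\mapsto x'$ from $\R^t$ onto $W$. It maps $V^0_j$ onto $W\cap V'_{k+j}$ for each $j\leq t$. Define an operator $F$ on $\R^t$ by letting $(I+F)x$ be the vector of the last $t$ coordinates of $x'$.

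\textbf{Bound on $F$: }Let $a,b\in[t]$. By the definition of $u_a$ and parts 2 and 3 of Lemma \ref{lem:first-order},
\begin{align*}
z_b'(k+a)&=u_a(z_b')-\sum_{j\leq k}u_a(e_j)\,z_b'(j)\\
&=\delta_{ab}+u_a(Ez_b)+\sum_{j\leq k}u_a(e_j)\,s_j\,\psi_j(z_b)+O(G^{-16}\rho).
\end{align*}
For $j=(\pi,i)$ with $i\leq r$, we have $s_j=O(\rho)$ and $|\psi_j(z_b)|\leq G^{-2}$. Since $\|u_a\|\leq G^2$, these indices contribute $O(\rho)$ to the sum. For $j=(\pi,r+1)$, the product $u_a(e_j)\psi_j(z_b)$ equals $1/(2G)$ if $\pi=(a,b)$ and vanishes otherwise. By \eqref{eq:cancel}, these indices contribute $-u_a(Ez_b)+O(d\rho)$. The terms $u_a(Ez_b)$ cancel, so every entry of $F$ is $O(d\rho)$. As $d\geq rt$ and $r$ is large,
\[
\|F\|\leq d^2\rho.
\]

\textbf{The remaining steps: }For $x\in\R^t$, the first $k$ coordinates of $x'$ have modulus at most $G^{-27}\|x\|\leq2G^{-27}\|(I+F)x\|$. So restriction to the last $t$ coordinates is an isometry from $W$ onto $\R^t$. Let $\iota$ be its inverse, and let $\Phi'':=\{f\circ\iota:f\in\Phi'\}$.

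If $f$ is within $\eta$ of $\varphi\in\Phi^0$, then so is $f\circ\iota$. If $\|f\|\leq1/2$, then $\|f\circ\iota\|\leq1/2$. If $f$ is within $\eta$ of some $\varphi_{j,s}$, then $\|f\circ\iota\|\leq2G^{-27}+6G^{-5}+\eta\leq1/2$. Thus $\Phi''$ is a perturbation of $\Phi^0$, and under $\iota$ the last $t$ steps of our run form a run of $(\Phi'',(I+F)V^0)$. The hypothesis on $(\Phi^0,V^0)$ now gives
\begin{equation}\label{eq:inner}
\|y_d\|\geq H\dist(y_d,W\cap V'_{d-1}).
\end{equation}

\textbf{The gain: }Let $x=\sum_b\alpha_bz_b\in\R^t$. By \eqref{eq:chain}, $x$ is congruent modulo $V_k$ to $\frac3G\sum_b\alpha_be_{(1,b),1}$, which has norm $3\|x\|/G$. Since $x'$ is congruent to $(I+E)x$ modulo $V'_k$, we conclude that
\[
\dist(w,V'_k)\leq\frac4G\|w\|\qquad\text{for all }w\in W.
\]
Apply this with $w=y_d-v$, where $v\in W\cap V'_{d-1}$ is closest to $y_d$. As $V'_k\subset V'_{d-1}$, \eqref{eq:inner} yields
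\[
\dist(y_d,V'_{d-1})\leq\frac4G\dist(y_d,W\cap V'_{d-1})\leq\frac4{GH}\|y_d\|.
\]
So the run has gain at least $GH/4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smoothed}]
The growth factor is invariant under scaling. The upper bound follows from part 2 of Theorem \ref{thm:upper}, applied to $\sigma^{-1}\bar A+\Xi$, together with $2+\sigma^{-1}\leq\sigma^{-2}$.

If $\log(1/\sigma)\leq\sqrt{\log n}$, the claimed lower bound is at most $1$ for large $n$, and there is nothing to prove. Otherwise, all entries of $\sigma\Xi$ have modulus at most $\epsilon:=\sqrt\sigma$ with probability $1-o(1)$. The number $N=\min(n,1/\epsilon)$ satisfies $N\geq\sigma^{-1/(2\alpha)}$, and hence $\log\log N\geq\frac13\log\log n$ for large $n$. Taking $\bar A$ to be the matrix $U$ of Theorem \ref{thm:lower} completes the proof.
\end{proof}

\end{document}
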